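\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{mainproblem}{Main Problem}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem*{setup}{Setup}

\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gtd}{gtd}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}
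\DeclareMathOperator{\Symp}{Sp}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title[The Borovik--Cherlin conjecture]{The Borovik--Cherlin conjecture on generic multiple transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Borovik--Cherlin conjecture: the only transitive and generically $(r+2)$-transitive permutation groups of finite Morley rank on a set of rank $r\ge 1$ are the groups $\PGL_{r+1}(F)$ in their natural action on $\PP^r(F)$. In particular, the degree of generic transitivity never exceeds $r+2$. No sharpness, $L$-group, or algebraicity hypothesis is made.

The proof is an induction on $r$ resting on three results: an estimate for the number of independent points of an orbit that are in general position, the existence of an involution with many fixed points, and a criterion for recognizing projective space from a single subset of corank $1$.
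\end{abstract}
\maketitle

\section{Introduction}

Any projective frame of $\PP^r(F)$ can be carried to any other by an element of $\PGL_{r+1}(F)$, and almost every $(r+2)$-tuple of points is a frame. This is the basic example of generic multiple transitivity, a notion studied by Popov for algebraic groups~\cite{Pop07} and by Borovik and Cherlin for groups of finite Morley rank~\cite{BC08}. Bounds on generic transitivity control the rank of primitive groups and, through binding groups, have consequences for algebraic differential equations~\cite{FM25}. We show here that projective space is the unique extremal example.

\subsection{The problem}
We write $\rk$ for Morley rank and refer to \cite{BN94,ABC08} for background. Definable means interpretable with parameters. A \emph{permutation group of finite Morley rank} is a faithful action $(G,X)$ definable in a structure of finite Morley rank.

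\begin{definition*}
The action of $G$ on $X$ is \emph{generically $t$-transitive} if some orbit of $G$ on $X^t$ has a complement of rank less than $\rk X^t$. It is \emph{generically sharply $t$-transitive} if, in addition, $G$ acts regularly on that orbit. The largest $t$ for which the action is generically $t$-transitive is denoted $\gtd(G,X)$.
\end{definition*}

The following has become known as the Borovik--Cherlin conjecture.

\begin{mainproblem}[{\cite[Problem~9]{BC08}}]
Show that a transitive and generically $(r+2)$-transitive permutation group of finite Morley rank on a set of rank $r\ge1$ is isomorphic to $(\PGL_{r+1}(F),\PP^r(F))$ for an algebraically closed field $F$.
\end{mainproblem}

The case $r=1$ follows from a theorem of Hrushovski, and the case $r=2$ is due to Alt\i nel and Wiscons~\cite{AW18}. In arbitrary rank, they obtained the conclusion for $2$-transitive groups whose point stabilizers have $(\PGL_r(F),\PP^{r-1}(F))$ as a quotient~\cite{AW19}. Berkman and Borovik solved the corresponding problem for modules~\cite{BB22,BB24}.

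The conjecture was proved for actions definable in algebraically closed fields of characteristic $0$ by Freitag and Moosa~\cite{FM25}, and in differentially closed fields of characteristic $0$ by Freitag, Jimenez, and Moosa~\cite{FJM25}. Recently, Karhum\"aki and Ramsey~\cite{KR26} proved it for algebraically closed fields of any characteristic. They also derived the general case from the Cherlin--Zilber Algebraicity Conjecture, which is open.

The starting point for this paper is \cite{AW25}. There, Alt\i nel and Wiscons divide the Main Problem into three parts: proving sharpness, proving $t\le r+2$ for sharp actions, and identifying the sharp actions with $t=r+2$. They settle the second part when the stabilizer of a generic $(t-1)$-tuple is an \emph{$L$-group}, that is, when its simple definable sections of odd type are algebraic.

\subsection{The theorem}
We solve the Main Problem in full.

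\begin{maintheorem}
Let $(G,X)$ be a transitive and generically $(r+2)$-transitive permutation group of finite Morley rank with $\rk X=r\ge1$. Then $(G,X)$ is definably isomorphic to $(\PGL_{r+1}(F),\PP^r(F))$ for some algebraically closed field $F$ of rank $1$.
\end{maintheorem}

In particular, both sharpness and the $L$-hypothesis can be deleted from the main theorem of \cite{AW25}. One also obtains an explicit form of the bound of Borovik and Cherlin on the rank of a primitive group.

\begin{maincorollary}
Let $(G,X)$ be a permutation group of finite Morley rank with $\rk X=r\ge1$.
\begin{enumerate}
\item If the action is generically $t$-transitive, then $t\le r+2$.
\item If the action is primitive and $r\ge3$, then $\rk G\le r(3r+1)/2$.
\end{enumerate}
\end{maincorollary}

\subsection{The strategy}
Let $t=\gtd(G,X)\ge r+2$. In $\PGL_{r+1}(F)$, the involution that exchanges two points of a frame and fixes the others is a reflection, at least in characteristic not $2$. Our aim is to find something resembling its fixed hyperplane. Groups containing an infinite elementary abelian $2$-group can be handled using known classification results, so suppose that $G$ has no such subgroup.

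Proposition~\ref{p.involution} provides an involution $z$ of one of two kinds. Either $z$ fixes a set of rank $r-1$, or some orbit $Y$ of $C_G^\circ(z)$ on $\Fix(z)$ contains $t-2$ points in general position. We would like to apply induction to $Y$, and for this we need \emph{generic} tuples from $Y$ to be in general position in $X$. For algebraic actions this is automatic, since the generic orbit is open. In our setting there is no topology. Proposition~\ref{p.points} is a substitute: in passing from special to generic tuples of $Y$, the number of points lost is less than half of the corank of $Y$.

This is enough for induction to force the corank of $Y$ to be at most $2$. We then find a set of corank $1$ whose generic $(r+1)$-tuples are not in general position. From such a set, Proposition~\ref{p.recognition} constructs projective coordinates on $X$.

The use of the symmetric group induced on a generic tuple comes from \cite{BC08,AW18,AW25}, and its action on a $2$-torus via a Frattini argument is central to \cite{BC08}. Other debts are noted as they arise.

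\subsection{Regarding classification results}
The classification of the simple groups of even and mixed type~\cite{ABC08} and the theorem of Berkman and Borovik are used only in Proposition~\ref{p.even}. In odd type we use just the general properties of $2$-tori listed in Fact~\ref{f.sylow}.

In \cite{AW25}, the $L$-hypothesis enters through a lower bound on the rank of a nonsolvable connected group admitting a faithful action of $\Alt(n)$. Our argument avoids that question and does not settle it.

\section{Three key ingredients}

The results of this section do not depend on the induction used to prove the Theorem.

\begin{setup}
Throughout this section, $(G,X)$ is a transitive permutation group of finite Morley rank with $G$ connected, $r=\rk X\ge 2$, and $t=\gtd(G,X)$. We work in a sufficiently saturated elementary extension of $G$ with its induced structure, so rank is definable and additive.
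\end{setup}

For $k\le t$, let $\cO_k$ be the generic orbit on $X^k$. Its members are said to be \emph{in general position}. The setwise stabilizer of $k$ points in general position induces $\Sym(k)$ on them. Their pointwise stabilizer has rank $\rk G-kr$, and its connected component, which we call the \emph{connected stabilizer}, is generically $(t-k)$-transitive on $X$.

For transitive actions of connected groups, generic $k$-transitivity passes to infinite quotients and to transitive finite covers. If a connected group $P$ is generically $2$-transitive with $x,y$ in general position, then $P_x^\circ$ and $P_y^\circ$ are conjugate, and their product is generic in $P$. (See \cite[Section~4]{AW18} for these remarks.) Consequently,
\begin{equation}\label{e.half}
\rk\phi(P)\le 2\rk\phi(P_x^\circ)\quad\text{for each definable homomorphism $\phi$ on $P$.}
\end{equation}

\begin{fact}[{\cite[Lemma~1.6]{BC08}}]\label{f.generic}
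In a transitive permutation group of finite Morley rank on a set of degree $1$, an element that fixes a generic subset pointwise is trivial.
\end{fact}

\begin{fact}[{Hrushovski, see \cite[Theorem~11.98]{BN94}}]\label{f.hru}
A transitive permutation group of finite Morley rank on a strongly minimal set has rank at most $3$. If its rank is $3$, it is $(\PGL_2(F),\PP^1(F))$ for a definable algebraically closed field $F$ of rank $1$.
\end{fact}

Recall also that an infinite field of finite Morley rank has no proper infinite definable subfield. Hence it has no nontrivial definable automorphism of finite order.

\subsection{Independent points on an orbit}

By a \emph{type} we mean a complete global type concentrated on $X$, and a \emph{hypersurface} is a type of rank $r-1$. We write $q^{(k)}$ for the type of a Morley sequence in $q$ of length $k$. Unless otherwise stated, realizations are taken over a small model $A$ over which all of the given data are defined. The facts we use about canonical bases can be found in \cite[Chapter~1]{Pi96}. The group $G$ acts on types, and the stabilizer $G_q$ of a type $q$ is definable.

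\begin{definition*}
For a type $q$, set $h(q)=\rk G/G_q$, and let $j(q)$ be the largest $j\le t$ such that $q^{(j)}$ is concentrated on $\cO_j$.
\end{definition*}

For example, the generic type of a hyperplane of $\PP^r(F)$ has $h(q)=j(q)=r$ when $\rk F=1$.

\begin{proposition}\label{p.points}
Let $q$ be a type of rank $r-c$ with $c\ge1$, and assume that $j=j(q)<t$.
\begin{enumerate}
\item\label{i.one} If $c=1$, then $h(q)=j$.
\item\label{i.two} If $c=2$, then either $h(q)\in\{2j,2j+1\}$, or there is a hypersurface $q'$ with $j(q')\le j$.
\item\label{i.orbit} Suppose $q$ is the generic type of an orbit $Y$ of a definable connected subgroup of $G$. If $Y$ contains $k$ points in general position, where $j<k\le t$, then $2(k-j)<c-1$.
\end{enumerate}
\end{proposition}

The idea of summing a strictly decreasing sequence of ranks is borrowed from the proof of \cite[Proposition~2.3]{BC08}.

\begin{proof}
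Let $g\in G$ be generic over $A$, and let $e$ be the coset $gG_q$. Then $e$ is a canonical base for $gq$ over $A$, and $\rk(e/A)=h(q)$. Let $y_1,y_2,\dots$ be a Morley sequence in $gq$ over $Ag$. It is independent and totally indiscernible over $\acl(Ae)$. For $i\ge 0$, set
\[\rho_i=\rk(y_{i+1}/Ay_1\dots y_i).\]
The $\rho_i$ are nonincreasing and at least $r-c$. The tuple $g^{-1}(y_1,\dots,y_m)$ realizes $q^{(m)}$ and is independent from $g$, so
\[\rho_0=\dots=\rho_{j-1}=r>\rho_j.\]
By additivity, $\rk(e/Ay_1\dots y_m)=h(q)-\sum_{i<m}(\rho_i-r+c)$. A canonical base is definable over a Morley sequence, so the left side vanishes for large $m$. Thus
\[h(q)=\sum_{i\ge0}(\rho_i-r+c).\]
This proves \eqref{i.one}.

Let $n$ be the least index with $\rho_n=\rho_{n+1}<r$, and write $\rho=\rho_n=r-\delta$. Note that $n\ge j$ and $1\le\delta\le c$. Let $q'$ be the global nonforking extension of the strong type of $y_{n+2}$ over $Ay_1\dots y_{n+1}$. It has rank $\rho$. Let $b$ be its canonical base.

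\begin{claim}
We have $b\in\acl(Ae)$, the sequence $y_1,\dots,y_{n+2}$ is a Morley sequence in $q'$ over $Ab$, and $\rk(b/A)\le j\delta+\delta(\delta-1)/2$.
\end{claim}
\begin{proofclaim}
For each $n$-element subset $I$ of $\{1,\dots,n+1\}$, indiscernibility gives $\rk(y_{n+2}/Ay_I)=\rho$, so $b\in\acl(Ay_I)$. The $y_i$ are independent over $Ae$, so $\acl(Aey_I)\cap\acl(Aey_J)=\acl(Aey_{I\cap J})$ for all sets of indices $I,J$. Hence $b\in\acl(Ae)$.

In particular, the $y_i$ are indiscernible over $Ab$. Since $y_{n+2}$ realizes $q'$ over $Aby_1\dots y_{n+1}$, the second assertion follows. As $b\in\acl(Ay_1\dots y_n)$, we obtain
\[\rk(b/A)=\rk(y_1\dots y_n/A)-n\rho=\sum_{i<n}(\rho_i-\rho).\]
The first $j$ terms equal $\delta$. By the choice of $n$, the remaining ones are distinct integers between $1$ and $\delta-1$.
\end{proofclaim}

Since $(y_1,\dots,y_{j+1})\notin\cO_{j+1}$, the claim shows that $j(q')\le j$.

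Suppose $c=2$. If $\rho_{j+1}=r-2$, then $h(q)\in\{2j,2j+1\}$. Otherwise $\rho_j=\rho_{j+1}=r-1$, and $q'$ is a hypersurface. This proves \eqref{i.two}.

For \eqref{i.orbit}, let $C$ be the connected group with orbit $Y$, and take $(x_1,\dots,x_k)\in Y^k\cap\cO_k$ with coordinates in $A$. Let $u\in C$ be generic over $Ag$, and set $x_i'=gux_i$. As $gu$ is generic in $G$ over $A$, we have $\rk(x_1'\dots x_k'/A)=kr$.

Each $ux_i$ is generic in $Y$ over $Ag$, so each $x_i'$ realizes $gq$ over $\acl(Ag)$. Since $b\in\acl(Ag)$, each $x_i'$ has the same type as $y_{n+2}$ over $Ab$, and therefore realizes $q'$ over $Ab$. The $x_i'$ are not independent over $Ab$, because they are in general position and $k>j(q')$. Hence
\[kr\le\rk(x_1'\dots x_k'/Ab)+\rk(b/A)<k(r-\delta)+j\delta+\delta(\delta-1)/2.\]
This gives $2(k-j)<\delta-1\le c-1$.
\end{proof}
\setcounter{claim}{0}

\subsection{Involutions with many fixed points}

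Say that a group of finite Morley rank is $U_2^\perp$ if it has no infinite elementary abelian $2$-subgroup. This property passes to definable sections. For an involution $z\in G$, we call the orbits of $C_G^\circ(z)$ on $\Fix(z)$ the \emph{components} of $z$.

\begin{proposition}\label{p.involution}
Assume that $G$ is $U_2^\perp$, that $r\ge 3$, and that $t\ge r+2$. Then some involution of $G$ has a component that has rank $r-1$ or contains $t-2$ points in general position.
\end{proposition}

A \emph{$2$-torus} is a divisible abelian $2$-group, and $d(\cdot)$ denotes the definable hull. We use without comment that $p$-elements of a definable quotient lift to $p$-elements.

\begin{fact}\label{f.sylow}
Let $L$ be a $U_2^\perp$ group of finite Morley rank.
\begin{enumerate}
\item The Sylow $2$-subgroups of $L$ are conjugate. Each is a finite extension of a $2$-torus of finite Pr\"ufer rank. For any $2$-torus $T\le L$, the group $N_L(T)/C_L(T)$ is finite \textup{(\cite{BP90}, \cite{BN94})}.
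\item If $L$ is connected, then the centralizer of any $2$-torus is connected \textup{(\cite[Theorem~1]{AB08})}.
\item If $L$ is connected, then every $2$-element lies in a $2$-torus \textup{(\cite[Theorem~3]{BuC09})}.
\end{enumerate}
\end{fact}

It follows that the maximal $2$-tori of $L$ are conjugate and that each $2$-subgroup normalizes one of them. If $L$ is connected, a $2$-element that centralizes a maximal $2$-torus lies in it. Also, $L$ has only finitely many classes of involutions. Indeed, if an involution $i$ normalizes a $2$-torus $T$ and $T^-$ is the subgroup it inverts, then the involutions of $iT$ lie in $iT^-$, and $[i,T]$ has finite index in $T^-$.

\begin{lemma}\label{l.components}
Assume $G$ is $U_2^\perp$, and let $z\in G$ be an involution.
\begin{enumerate}
\item\label{i.transitive} There are finitely many components of $z$. If $Y$ is one of them, with generic type $q$, then $C_G^\circ(z)$ is generically $j(q)$-transitive on $Y$.
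\item\label{i.steinberg} The quotient $C_G(z)/C_G^\circ(z)$ is a $2$-group.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar x\in\cO_k$. The orbits of $C_G(z)$ on $\cO_k\cap\Fix(z)^k$ correspond to the $G_{\bar x}$-classes in $z^G\cap G_{\bar x}$, so there are finitely many. Taking $k=1$ and $k=j(q)$ gives \eqref{i.transitive}.

Part \eqref{i.steinberg} is a weak form of a theorem of Deloro~\cite{De09}, and we include a proof. Let $T$ be a maximal $2$-torus of $C_G^\circ(z)$, so $z\in T$. By a Frattini argument, each coset of $C_G^\circ(z)$ in $C_G(z)$ contains an element $w$ normalizing $T$. Some power $v=w^{2^m}$ acts on $T$ with odd order $n$. The image $T_1$ of the endomorphism $a\mapsto aa^v\cdots a^{v^{n-1}}$ of $T$ is a $2$-torus that contains $z$ and is centralized by $v$. As $C_G(T_1)$ is connected, $v\in C_G(T_1)\le C_G^\circ(z)$.
\end{proof}

The next lemma takes the place of the generation theorem for four-groups whose absence in odd type is discussed in \cite{AW25}.

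\begin{lemma}\label{l.weight}
Assume $G$ is $U_2^\perp$. Let $E\le G$ be an elementary abelian $2$-group such that $N_G(E)/C_G(E)$ has even order. Then $E$ normalizes some $2$-torus that it does not centralize.
\end{lemma}
\begin{proof}
Suppose not. Choose a $2$-element $w\in N_G(E)\setminus C_G(E)$ with $w^2\in C_G(E)$. The $2$-group $E\langle w\rangle$ normalizes a maximal $2$-torus $R$ of $C_G(w^2)$. Since $w^2$ lies in a maximal $2$-torus of $G$, the torus $R$ is maximal in $G$. By assumption $E$ centralizes $R$, so $E\le R$.

The $2$-torus $R^+=\{aa^w: a\in R\}$ is centralized by $w$ and contains $[E,w]$. As $C_G(R^+)$ is connected, $w$ lies in a $2$-torus of $C_G(R^+)$. That torus is contained in $D=C_G([E,w]\langle w\rangle)$. Since $w$ is central in $D$, it lies in every maximal $2$-torus of $D$.

Now $E$ normalizes $[E,w]\langle w\rangle$, hence $D$, and hence some maximal $2$-torus of $D$. By assumption, $E$ centralizes this torus. Thus $E$ centralizes $w$, a contradiction.
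\end{proof}

We also need a lemma on finite groups. The reduction in its proof follows Feit and Tits~\cite{FT78}.

\begin{fact}[{\cite{Wa76}}]\label{f.wagner}
For $n\ge9$, a faithful linear representation of $\Alt(n)$ in characteristic $2$ has dimension at least $n-2$.
\end{fact}

\begin{lemma}\label{l.dickson}
Let $n\ge4$, and let $\pi\colon\Gamma\to\Sym(n)$ be a surjective homomorphism. If $\Gamma$ acts linearly on an $\mathbb{F}_2$-space $V$ with $\dim V\le n-3$, then $\pi(C_\Gamma(V))\ge\Alt(n)$.
\end{lemma}
\begin{proof}
This is trivial for $n=4$. For $n\ge5$, a counterexample makes $\Sym(n)$ a section of $\GL_{n-3}(2)$. That is impossible for $n=5,6$, since $5$ does not divide $|\GL_3(2)|$. It is impossible for $n=7,8$, since $\GL_5(2)$ has no element of order $10$.

Let $n\ge9$. Choose a finite group $\Delta\le\GL_m(\overline{\mathbb{F}}_2)$ with a quotient $\Delta/\Delta_0\cong\Alt(n)$, taking first $m$ and then $|\Delta|$ minimal. We assume $m\le n-3$ and seek a contradiction. No proper subgroup of $\Delta$ maps onto $\Alt(n)$. So $\Delta$ is perfect, its proper subgroups have index at least $n$, and its proper normal subgroups lie in $\Delta_0$. Moreover, $\Delta_0$ lies in the Frattini subgroup, so it is nilpotent. By minimality of $m$, the group $\Delta$ is irreducible, and hence $|\Delta_0|$ is odd. Since $m<n$, Clifford's theorem shows that normal subgroups act homogeneously. In particular, the abelian ones consist of scalars.

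Suppose $\Delta_0$ is not central, and let $R\le\Delta_0$ be minimal among the noncentral normal subgroups of $\Delta$. Then $R$ is a nonabelian $p$-group, with $p$ odd, whose center and Frattini subgroup are scalar. Thus $R/Z(R)$ is a nondegenerate symplectic space over $\mathbb{F}_p$, of dimension $2e$ say, and $p^e\le m$. As $\Delta$ is perfect, the three subgroups lemma shows that it acts nontrivially on $R/Z(R)$. So $\Alt(n)$ is a section of $\Symp_{2e}(p)$. However, $n\ge3^e+3\ge4e+2$, which gives
\[|\Symp_{2e}(p)|<p^{e(2e+1)}\le(n-3)^{n/2}<n^{n/2}/2\le n!/2.\]

Therefore $\Delta_0$ is central of odd order. The Schur multiplier of $\Alt(n)$ has order $2$, so $\Delta_0=1$, contrary to Fact~\ref{f.wagner}.
\end{proof}

For a finite elementary abelian $2$-group $V$, we regard the dual $V^*$ as the group of characters $V\to\{\pm1\}$. Suppose $V$ acts on a $2$-torus $T$. For $\chi\in V^*$, the image of $\varepsilon_\chi=\sum_{v\in V}\chi(v)v$ is a subtorus $T_\chi$ on which $V$ acts by $\chi$. By divisibility, $T$ is the product of the $T_\chi$.

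\begin{proof}[Proof of Proposition~\ref{p.involution}]
Assume that no component of an involution contains $t-2$ points in general position. Fix $(x_1,\dots,x_t)\in\cO_t$, with pointwise stabilizer $K$ and setwise stabilizer $\hat K$. Let $\pi\colon\hat K\to\Sym(t)$ be the natural surjection. Note that $t\ge 5$.

\begin{claim}
$K$ contains an involution.
\end{claim}
\begin{proofclaim}
Otherwise, $(1\,2)$ lifts to an involution $z$, and $\langle z\rangle$ is a Sylow $2$-subgroup of $K\langle z\rangle$. By a Frattini argument, $C_{\hat K}(z)$ induces every permutation of $x_3,\dots,x_t$. By Lemma~\ref{l.components}\eqref{i.steinberg}, every $3$-cycle of these points is induced by an element of $C_G^\circ(z)$. So they lie in a single component of $z$, against our assumption.
\end{proofclaim}

Let $S\neq 1$ be a Sylow $2$-subgroup of $K$, let $T$ be its maximal $2$-torus, and set $\Gamma=N_{\hat K}(S)$. Then $\pi(\Gamma)=\Sym(t)$. Let $\ell$ be the odd member of $\{t-2,t-1\}$, and call $\gamma\in\Gamma$ \emph{long} if $\pi(\gamma)$ is an $\ell$-cycle. The square of a long element is long.

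\begin{claim}\label{c.long}
Let $V$ be a nontrivial $\Gamma$-invariant elementary abelian section of $S$. Then no long element fixes a nonzero vector of $V$ or of $V^*$. Consequently, $\pi(C_\Gamma(V))=1$ and $\dim V\ge t-2$.
\end{claim}
\begin{proofclaim}
Suppose a long element $\gamma$ fixes such a vector. Some power of $\gamma$ centralizes both the torsion group $T$ and the finite group $S/T$, so $\gamma$ induces an automorphism of $S$ of finite order. After repeated squaring, we may assume this order is odd. By Maschke's theorem, $\gamma$ fixes a nonzero vector of $V$ in either case.

A preimage of this vector lies in a finite $\gamma$-invariant subgroup of $S$. By coprime action, $\gamma$ centralizes an involution $z\in S$. By Lemma~\ref{l.components}\eqref{i.steinberg}, $C_G^\circ(z)$ contains a long element. So $\ell$ of the $x_i$ lie in one component of $z$, against our assumption.

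Thus the normal subgroup $\pi(C_\Gamma(V))$ of $\Sym(t)$ does not contain $\Alt(t)$. It is therefore trivial, and Lemma~\ref{l.dickson} gives the bound on $\dim V$.
\end{proofclaim}

\begin{claim}\label{c.central}
$T\le Z(S)$.
\end{claim}
\begin{proofclaim}
Otherwise, let $V$ be generated by the central involutions of the finite $2$-group $S/C_S(T)$. It acts faithfully on $T$, and $\dim V\ge t-2\ge r$ by Claim~\ref{c.long}. So there are distinct characters $\chi_1,\dots,\chi_r$ of $V$ with $T_{\chi_i}\ne1$. Set $D_i=d(T_{\chi_1}\cdots T_{\chi_i})$, with $D_0=1$. The definable endomorphism $\varepsilon_{\chi_{i+1}}$ of $d(T)$ kills $D_i$ but not $T_{\chi_{i+1}}$, so $T_{\chi_{i+1}}\not\le D_i$.

As in \cite{BC08}, we consider a generic orbit of $d(T)$. This group is divisible abelian, so it has only countably many torsion elements. Let $y\in X$ be generic over them. By Fact~\ref{f.generic}, the stabilizer $Q$ of $y$ in $d(T)$ is torsion-free. Then $D_iQ/D_i$ is torsion-free as well, so the connected group $D_{i+1}$ is not contained in $D_iQ$. The groups $D_iQ$ therefore have strictly increasing ranks, and $d(T)y$ has rank $r$.

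So $K$ has a generic orbit on $X$. This makes $G$ generically $(t+1)$-transitive, contrary to the definition of $t$.
\end{proofclaim}

Let $E$ be generated by the involutions of $Z(S)$. It is finite, and it is nontrivial by the first and third claims. Set $x=x_t$. Call a nontrivial $\chi\in E^*$ a \emph{weight} if $E$ acts by $\chi$ on some $2$-torus of $G$ that does not fix $x$.

\begin{claim}
There are $t-3$ linearly independent weights.
\end{claim}
\begin{proofclaim}
By Claim~\ref{c.long}, $\Gamma/C_\Gamma(E)$ maps onto $\Sym(t)$, so Lemma~\ref{l.weight} applies to $E$. Hence $E$ acts by a nontrivial character on some $2$-torus $R\ne1$. If $R\le K$, then a $K$-conjugate of $RE$ lies in $S$, against Claim~\ref{c.central}. So $R$ moves some $x_i$. Conjugating by $\Gamma$, we see that weights exist.

The span $W\le E^*$ of the weights is nonzero and invariant under $\Gamma_x$, which maps onto $\Sym(t-1)$. If $\dim W\le t-4$, then Lemma~\ref{l.dickson} gives a long element that centralizes $W$. This contradicts Claim~\ref{c.long}.
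\end{proofclaim}

Let $\chi_1,\dots,\chi_{t-3}$ be independent weights, with corresponding $2$-tori $R_1,\dots,R_{t-3}$. For $0\le i\le t-3$, set
\[L_i=d(\langle R_1,\dots,R_i\rangle)\quad\text{and}\quad E_i=E\cap\ker\chi_1\cap\dots\cap\ker\chi_i.\]
Then $L_i$ is connected, normalized by $E$, and centralized by $E_i$. So $E_i$ fixes $L_ix$ pointwise.

An element $a\in E_i\setminus E_{i+1}$ inverts $R_{i+1}$. If it fixed $R_{i+1}x$ pointwise, then every square in $R_{i+1}$, hence all of $R_{i+1}$, would fix $x$. So $a$ acts nontrivially on $L_{i+1}x$. Applying Fact~\ref{f.generic} to the group induced by $L_{i+1}E$ on $L_{i+1}x$, we find that $\rk L_ix<\rk L_{i+1}x$.

Thus $\rk L_{t-3}x\ge t-3\ge r-1$. Since $\dim E\ge t-2$, there is an involution $z\in E_{t-3}$, and $\rk\Fix(z)\ge r-1$. By Fact~\ref{f.generic} and Lemma~\ref{l.components}\eqref{i.transitive}, $z$ has a component of rank $r-1$.
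\end{proof}
\setcounter{claim}{0}

\subsection{Recognition from a hypersurface}

\begin{proposition}\label{p.recognition}
Assume that $t\ge r+2$ and that there is a hypersurface $q$ with $j(q)\le r$. Then $(G,X)$ is definably isomorphic to $(\PGL_{r+1}(F),\PP^r(F))$ for an algebraically closed field $F$ of rank $1$.
\end{proposition}

We first construct the analogue of a pencil of hyperplanes.

\begin{lemma}\label{l.pencil}
Let $q$ be a hypersurface with $j=j(q)<t$, and let $\bar y=(y_1,\dots,y_j)$ realize $q^{(j)}$. Set $N=G_q^\circ$, $P=G^\circ_{y_1,\dots,y_{j-1}}$, and $M=(N\cap P)^\circ$.
\begin{enumerate}
\item The orbit $Y=Ny_1$ has generic type $q$, and $N\bar y$ is generic in $Y^j$.
\item We have $G^\circ_{\bar y}\le M$ and $\rk P/M=1$.
\item $P$ is generically $(t-j+1)$-transitive on $P/M$. Hence $j\ge t-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $n\in N$ is generic over $\bar y$, then $n\bar y$ realizes $q^{(j)}$. So $\rk Ny_i\le r-1$ for each $i$, and $\rk N\bar y\le j(r-1)$. By Proposition~\ref{p.points}\eqref{i.one}, $\rk N=\rk G-j$. Therefore
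\[\rk N_{\bar y}\ge\rk G-j-j(r-1)=\rk G_{\bar y}.\]
Equality must hold, so $G_{\bar y}^\circ\le N$ and $\rk N\bar y=j(r-1)$. It follows that each $Ny_i$ has rank $r-1$ and generic type $q$, so these orbits coincide. Moreover, $\rk M=\rk N-(j-1)(r-1)=\rk P-1$.

Finally, $P/M$ is a quotient of $P/G_{\bar y}^\circ$, which is a finite cover of the generic orbit of $P$ on $X$. So $P$ is generically $(t-j+1)$-transitive on $P/M$, and $t-j+1\le3$ by Fact~\ref{f.hru}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.recognition}]
We use the notation of Lemma~\ref{l.pencil}. That lemma gives $j=r$ and $t=r+2$, and it shows that $P$ induces $\PGL_2(F)$ on $P/M$ for a field $F$ of rank $1$. For $g\in G$, say that the translate $gq$ \emph{passes through} the set $\{gy_1,\dots,gy_r\}$. Since $N$ induces all permutations of $\bar y$, the conclusions of the lemma apply to $gq$ and any ordering of this set.

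Fix $x_0,\dots,x_{r+1}$ in general position. Let $H$ be the connected stabilizer of $x_0,\dots,x_r$. For $0\le i\le r$, let $B_i$ be the connected stabilizer of the points $x_0,\dots,x_r$ other than $x_i$, and set $B=B_0$. For $1\le i\le r$, let $P_i$ be the connected stabilizer of the points $x_1,\dots,x_r$ other than $x_i$, and choose a translate $q_i$ of $q$ through $\{x_0,\dots,x_r\}\setminus\{x_i\}$. Set $N_i=G_{q_i}^\circ$ and $M_i=(N_i\cap P_i)^\circ$.

We have surjections $\phi_i\colon P_i\to\PGL_2(F)$ such that $M_i$ is the preimage of a Borel subgroup, and $B_i\le M_i$. The groups $B$ and $B_i$ are conjugate in $P_i$ and have generic product, so their images are distinct Borel subgroups. The group $\phi_i(H)$ lies in the intersection of these, and by \eqref{e.half} it equals the intersection. We may thus identify $\phi_i(B)$ with $\AGL_1(F)=F\rtimes F^\times$ so that $\phi_i(H)=F^\times$. Let $\chi_i\colon H\to F^\times$ be the restriction of $\phi_i$, and set $J_i=B\cap\ker\phi_i$.

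\begin{claim}
If $i\ne k$, then $\ker\chi_k\not\le\ker\chi_i$.
\end{claim}
\begin{proofclaim}
The group $HJ_i^\circ$ has corank $1$ in $B$ and lies in $N_i$. So the orbit $HJ_i^\circ x_0$ has rank $r-1$ and generic type $q_i$.

Suppose $\ker\chi_k\le\ker\chi_i$. Then the image of $H$ under $(\phi_i,\phi_k)$ has rank $1$, so the image of $B$ has rank at most $2$ by \eqref{e.half}. This forces $J_i^\circ=J_k^\circ$, so $q_i=q_k$ and $N_i=N_k$. But $N_kx_i$ has rank $r-1$, whereas $N_ix_i$ contains the generic set $B_ix_i$.
\end{proofclaim}

\begin{claim}\label{c.product}
The map $\phi=(\phi_1,\dots,\phi_r)\colon B\to\AGL_1(F)^r$ is an isomorphism that takes $H$ onto $(F^\times)^r$.
\end{claim}
\begin{proofclaim}
The subgroup $\phi([B,B])\le F^r$ is $H$-invariant and projects onto each coordinate. Fix $i$, and for $k\ne i$ choose $h_k\in\ker\chi_k\setminus\ker\chi_i$. The operator $\prod_{k\ne i}(h_k-1)$ maps $\phi([B,B])$ onto the $i$th axis. Hence $F^r\le\phi(B)$. By \eqref{e.half},
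\[r+\rk\phi(H)\le\rk\phi(B)\le2\rk\phi(H).\]
So $\phi(H)=(F^\times)^r$, and $\phi$ is onto.

A normal subgroup of $B$ contained in $H$ fixes $Bx_0$ pointwise, so it is trivial by Fact~\ref{f.generic}. Both $H$ and $H\ker\phi$ have corank $r$ in $B$, so this applies to $(\ker\phi)^\circ$. Thus $\ker\phi$ is finite, hence central in $B$, and the connected group $H$ is abelian.

Now any $a\in\ker\phi$ preserves the generic orbit $Hx_{r+1}$ of $H$. Choose $h\in H$ with $ax_{r+1}=hx_{r+1}$. Then $h^{-1}a$ fixes $Hx_{r+1}$ pointwise, so $a=h$. Therefore $\ker\phi\le H$, and $\ker\phi=1$.
\end{proofclaim}

In particular, $\rk G=\rk B+r^2=r(r+2)$. As $H$ is self-normalizing in $B$, we have $B_{x_0}=H$. So we may identify the generic set $Bx_0$ with $F^r$ via $u\mapsto ux_0$. The point $x_{r+1}$ lies in the generic orbit of $H$, and after rescaling we may assume that $x_{r+1}=(1,\dots,1)$.

Let $\Sigma$ be the finite group of elements of $G$ that fix $x_{r+1}$ and permute $x_0,\dots,x_r$. Let $\Sigma_0$ be the stabilizer of $x_0$ in $\Sigma$. Then $\Sigma$ normalizes $H$, and $\Sigma_0$ normalizes $B$.

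\begin{claim}
The action of $G$ is generically sharply $(r+2)$-transitive, and we may assume that $\Sigma_0\cong\Sym(r)$ acts on $F^r$ by permuting coordinates.
\end{claim}
\begin{proofclaim}
The minimal normal subgroups of $B$ are the axes $U_1,\dots,U_r$ of $F^r$, and $U_i$ is the only one not contained in $J_i$. This labelling does not depend on the choice of the $q_i$. Indeed, if we change just one $q_i$, then Claim~\ref{c.product} still holds, and the other $r-1$ axes keep their labels. Hence $\Sigma_0$ permutes the $U_i$ as it permutes the $x_i$.

Suppose $\sigma\in\Sigma_0$ takes $U_i$ to $U_k$. The resulting map $F\to F$ is additive, fixes $1$, and normalizes the group of scalar multiplications. So it is a definable field automorphism. If $i=k$, it has finite order and is therefore trivial. In particular, the stabilizer of $x_0,\dots,x_{r+1}$ fixes $F^r$ pointwise, so it is trivial. Also, all elements of $\Sigma_0$ taking $U_1$ to $U_k$ induce the same field automorphism, which we use to redefine the $k$th coordinate and the character $\chi_k$.
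\end{proofclaim}

Thus $\Sigma\cong\Sym(r+1)$. Let $\tau\in\Sigma$ be the transposition of $x_0$ and $x_1$.

\begin{claim}
On $(F^\times)^r$, we have $\tau(a_1,\dots,a_r)=(1/a_1,a_2/a_1,\dots,a_r/a_1)$.
\end{claim}
\begin{proofclaim}
Let $\Lambda$ be the group of definable homomorphisms $H\to F^\times$, written additively. It is a free left module, with basis $\chi_1,\dots,\chi_r$, over the ring $\mathcal E$ of definable endomorphisms of $F^\times$. This ring has no additive torsion, since $F^\times$ is divisible. The group $\Sigma$ acts $\mathcal E$-linearly on $\Lambda$, and $\Sigma_0$ permutes the basis. As $hx_{r+1}=(\chi_1(h),\dots,\chi_r(h))$ and $\tau$ fixes $x_{r+1}$, we must show that $\tau\chi_1=-\chi_1$ and $\tau\chi_i=\chi_i-\chi_1$ for $i\ge2$.

By sharpness, $G_{x_2,\dots,x_r}$ is in definable bijection with a generic subset of $X^3$, so it is connected. Hence $\tau\in P_1$. Since $\tau$ exchanges $B$ and $B_1$, its image under $\phi_1$ exchanges the two Borel subgroups containing $\phi_1(H)$. So $\tau\chi_1=-\chi_1$.

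Let $i\ge2$, let $\sigma\in\Sigma$ be the transposition of $x_1$ and $x_i$, and set $\psi=\tau\chi_i=\tau\sigma\chi_1$. Then
\[\sigma\psi=\sigma\tau\sigma\chi_1=\tau\sigma\tau\chi_1=-\psi.\]
So $\psi=\beta(\chi_i-\chi_1)$ for some $\beta\in\mathcal E$. Applying $\tau$ gives
\[\chi_i=\beta(\psi+\chi_1)=\beta^2\chi_i+(\beta-\beta^2)\chi_1.\]
Thus $\beta=\beta^2=1$.
\end{proofclaim}

We now regard $F^r$ as a generic subset of both $X$ and $\PP^r(F)$. The pairs in $G\times\PGL_{r+1}(F)$ whose entries agree on a generic subset of $F^r$ form a definable subgroup. By Fact~\ref{f.generic}, it is the graph of an isomorphism $\theta$ between subgroups of the two factors. By the claims, the image of $\theta$ contains the diagonal matrices, the permutation matrices, and the translations of $F^r$. These generate $\PGL_{r+1}(F)$. As $G$ is connected of rank $r(r+2)$, the domain of $\theta$ is $G$.

Finally, let $x\in F^r$ be generic, let $g\in G$ be arbitrary, and let $k\in G$ be generic over $x$ and $g$. Each of $k$ and $kg$ is independent from $x$, so $kx=\theta(k)x$ and $kgx=\theta(kg)x$. Hence $g$ fixes $x$ if and only if $\theta(g)$ does. So $\theta$ matches the point stabilizers of the two transitive actions, and they are definably isomorphic.
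\end{proof}
\setcounter{claim}{0}

\section{Proof of the main result}

We argue by induction on $r$. The Theorem holds for $r=1$ by Fact~\ref{f.hru} and for $r=2$ by \cite[Theorem~A]{AW18}, so let $r\ge3$.

It suffices to treat connected $G$. Indeed, $X$ has degree $1$, and $G^\circ$ is transitive and generically $(r+2)$-transitive \cite[Lemmas~1.8 and~1.9]{BC08}. Suppose $(G^\circ,X)=(\PGL_{r+1}(F),\PP^r(F))$. Then $G=G^\circ K$, where the stabilizer $K$ of a frame is finite. The line through $x$ and $y$ is the complement of the generic orbit of $G_{x,y}^\circ$, so $K$ consists of collineations. By the fundamental theorem of projective geometry, these are induced by definable field automorphisms of finite order. Hence $K=1$.

\begin{setup}
For the rest of the proof, $(G,X)$ is a counterexample to the Theorem with $G$ connected and $r\ge3$ minimal, and $t=\gtd(G,X)\ge r+2$.
\end{setup}

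Thus, if a definable group acts transitively and generically $k$-transitively on a set of rank $s$ with $1\le s<r$, then $k\le s+2$. In the case of equality, the induced permutation group is $(\PGL_{s+1}(F),\PP^s(F))$ with $\rk F=1$.

\begin{lemma}\label{l.nohyper}
Every hypersurface $q$ satisfies $j(q)=t$. Consequently, if $D\le G$ is definable and $\rk D>\rk G-tr$, then $\rk\Fix(D)\le r-2$.
\end{lemma}
\begin{proof}
Suppose $j=j(q)<t$, and adopt the notation of Lemma~\ref{l.pencil}. Induction applied to $(N,Y)$ gives $j\le r+1$, so $j=r+1$ by Proposition~\ref{p.recognition}. Then $N$ acts on $Y$ as $\PGL_r(F)$ on $\PP^{r-1}(F)$. Since $M$ fixes $y_1,\dots,y_r$, it acts on $Y$ through a torus $(F^\times)^{r-1}$.

Let $Q\le M$ be the kernel of $P$ on $P/M$, and let $Q_1$ be the kernel of $Q$ on $Y$. As $Q_1$ fixes $y_{r+1}$, whose $P$-orbit is generic in $X$, the $P$-conjugates of $Q_1$ intersect trivially. By the descending chain condition, $Q$ embeds definably in a finite power of $F^\times$. Since $\rk F=1$, the group $F^\times$ is a good torus, and hence so is $Q^\circ$. By the rigidity of good tori (see \cite{Ch05,ABC08}), $Q^\circ$ is central in $P$.

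Therefore $Q^\circ\cap G_{\bar y}$ fixes $Py_{r+1}$ pointwise and is trivial. So $G_{\bar y}^\circ$ embeds in $M/Q^\circ$, which has rank at most $2$ by Fact~\ref{f.hru}. But $\rk G_{\bar y}\ge(t-j)r\ge3$, a contradiction.

For the last statement, a set of rank at least $r-1$ carries a hypersurface, so it contains $t$ points in general position. Their stabilizer has rank $\rk G-tr$.
\end{proof}

We next dispose of characteristic $2$.

\begin{proposition}\label{p.even}
$G$ is $U_2^\perp$.
\end{proposition}

The passage to a primitive quotient and the dimension count for parabolic subgroups follow Karhum\"aki and Ramsey~\cite{KR26}. We need the following results.

\begin{fact}\label{f.classification}\
\begin{enumerate}
\item\label{i.bb} If a group of finite Morley rank acts definably, faithfully, and generically $m$-transitively by automorphisms on an infinite connected abelian group $V$, then $m\le\rk V$ \textup{(\cite[Theorem~1]{BB24})}.
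\item\label{i.abc} A simple group of finite Morley rank that is not $U_2^\perp$ is an algebraic group over a definable algebraically closed field of characteristic $2$ \textup{(\cite{ABC08})}.
\item\label{i.inner} In a structure of finite Morley rank, a connected definable group of automorphisms of a simple algebraic group consists of inner automorphisms \textup{(\cite[Theorem~8.4]{BN94})}.
\item\label{i.poizat} If $F$ is a field of finite Morley rank and positive characteristic, then an infinite simple definable subgroup of $\GL_n(F)$ is definably isomorphic to an algebraic group over $F$ \textup{(\cite[Th\'eor\`eme~1]{Poi01})}.
\item\label{i.bt} An abstract homomorphism with Zariski dense image between adjoint simple algebraic groups over algebraically closed fields is the composite of a field embedding and an isogeny \textup{(\cite{BT73})}. In particular, the two groups have the same dimension.
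\end{enumerate}
\end{fact}

The next lemma is a variant of the standard strong embedding argument for groups of degenerate type found in \cite{ABC08}.

\begin{lemma}\label{l.unipotent}
Let $\Gamma=LU$ be a group of finite Morley rank, where $L$ and $U$ are definable and connected, $L$ is normal and $U_2^\perp$, and $U$ is an elementary abelian $2$-group. Then $[L,U]=1$.
\end{lemma}
\begin{proof}
As $L\cap U$ is finite and $[L,U]$ is connected, it suffices to show that $U$ is normal. Take a counterexample of least rank. Note that $U$ is maximal among the definable connected $2$-subgroups of bounded exponent. So $U$ is the only maximal such subgroup of the abelian group $UZ(\Gamma)$, and $\Gamma/Z(\Gamma)$ is again a counterexample. Hence $Z(\Gamma)$ is finite, and after factoring it out we may assume $Z(\Gamma)=1$.

Let $S\ge U$ be a Sylow $2$-subgroup. By \cite{BP90}, $S$ has a unique maximal definable connected subgroup of bounded exponent, so $U$ is normal in $S$. For $a\in S$, the connected group $[U,a]$ lies in $U\cap L$. Thus $U\le Z(S)$, and every $2$-subgroup of $\Gamma$ centralizes a conjugate of $U$.

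If an involution $i$ centralizes a conjugate $U_i$ of $U$, then $U_i$ is normal in $C_\Gamma^\circ(i)$ by minimality, so $U_i$ is unique. It follows that $U_i=U_k$ whenever $i$ and $k$ commute. Choose involutions $u,v\in U$ that differ modulo $L$. For any $g\in\Gamma$, the involutions $u$ and $v^g$ are not conjugate, so some involution commutes with both \cite[Proposition~10.2]{BN94}. Hence $U=U_u=U_{v^g}=U^g$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.even}]
Suppose not, and fix $x\in X$. By induction, $G_x$ has finite index in every proper definable subgroup containing it. The nontrivial group $G_x^\circ$ is not normal, so $N_G(G_x^\circ)$ is a maximal proper definable subgroup. We obtain a definably primitive quotient $\bar X$ of $X$ with finite fibers. The group $\bar G$ induced on $\bar X$ is a quotient of $G$ by a finite subgroup. Let $\bar M$ be a point stabilizer in $\bar G$.

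Let $U\le\bar G$ be an infinite definable connected elementary abelian $2$-group. Let $L$ be a minimal definable normal subgroup of $\bar G$ inside the normal closure of $U$. Then $L$ is transitive on $\bar X$, hence infinite and connected. If $L$ is abelian, then it is regular, and $\bar M$ acts faithfully and generically $(r+1)$-transitively on it. This contradicts Fact~\ref{f.classification}\eqref{i.bb}.

So $L$ is nonabelian, and since $\bar G$ is connected, $L$ is simple. Moreover, $U$ does not centralize $L$. By Lemma~\ref{l.unipotent} and Fact~\ref{f.classification}\eqref{i.abc}, $L$ is algebraic over a field $F$ of characteristic $2$. By Fact~\ref{f.classification}\eqref{i.inner}, $\bar G=L\times C_{\bar G}(L)$. If the second factor were nontrivial, then both would be regular, giving $\rk\bar G=2r$. Thus $\bar G=L$.

Suppose $\bar M$ is Zariski dense in $L$. Then so is every nontrivial normal subgroup of $\bar M^\circ$. A minimal definable one is therefore nonabelian, hence simple. By Fact~\ref{f.classification}\eqref{i.poizat} and \eqref{i.bt}, it has the same rank as $L$, which is absurd. So $\bar M$ is a maximal closed subgroup. With $d=\dim L/\bar M$, we have
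\begin{equation}\label{e.dim}
r=d\rk F\ge d\quad\text{and}\quad\dim L\ge(r+2)d.
\end{equation}

By \cite[Section~30.4]{Hu75}, either $\bar M$ is parabolic or $\bar M^\circ$ is reductive. In the latter case, let $m\ge1$ be the dimension of a maximal torus of $\bar M$. The nonzero weights of this torus on $\Lie(L)/\Lie(\bar M)$ occur in opposite pairs. They span a lattice of rank $m$, since the torus acts faithfully on $L/\bar M$. So $d\ge2m$, and $\dim\bar M\ge d(d+1)>4m^2$. No reductive group of Lie rank $m$ is this large.

Hence $\bar M$ is parabolic. The least codimension of a proper parabolic subgroup is as follows.
\[\begin{array}{c|cccccccc}
\text{type}&A_\ell&B_\ell,C_\ell\ (\ell\ge2)&D_\ell\ (\ell\ge4)&G_2&F_4&E_6&E_7&E_8\\ \hline
\dim L&\ell^2+2\ell&2\ell^2+\ell&2\ell^2-\ell&14&52&78&133&248\\
\text{codim.}&\ell&2\ell-1&2\ell-2&5&15&16&27&57
\end{array}\]
By \eqref{e.dim}, the type is $A_\ell$ with $\ell=d=r$. So $\rk F=1$, and $\bar X$ is $\PP^r(F)$ or its dual. The preimage in $X$ of a hyperplane has rank $r-1$ and does not contain $r+1$ points in general position. This contradicts Lemma~\ref{l.nohyper}.
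\end{proof}

We can now finish the induction.

\begin{proof}[Proof of the Theorem]
By Proposition~\ref{p.even}, we may choose an involution $z$ and a component $Y$ as in Proposition~\ref{p.involution}. Let $q$ be the generic type of $Y$, and write $\rk Y=r-c$ and $j=j(q)$. We have $c\ge1$ by Fact~\ref{f.generic}. Also $r-c\ge1$, because $Y$ is an orbit of a connected group and has more than one point. By Lemma~\ref{l.components}\eqref{i.transitive} and induction,
\begin{equation}\label{e.j}
j\le r-c+2\le t-c.
\end{equation}
So $j<t$, and Lemma~\ref{l.nohyper} gives $c\ge2$. Thus $Y$ contains $t-2$ points in general position.

Suppose $j<t-2$. Then $t-2-j\ge\max(1,c-2)$, so $2(t-2-j)\ge c-1$. This contradicts Proposition~\ref{p.points}\eqref{i.orbit}. Hence $j\ge t-2$, and \eqref{e.j} yields
\[c=2,\qquad j=r,\qquad t=r+2.\]
By Proposition~\ref{p.points}\eqref{i.two} and Lemma~\ref{l.nohyper}, $h(q)=2r+\epsilon$ with $\epsilon\in\{0,1\}$.

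Let $N=G_q^\circ$, which contains $C_G^\circ(z)$, and let $\bar y$ realize $q^{(r)}$. The orbit $Ny_1$ contains $Y$ and again has generic type $q$, so we replace $Y$ by it. Then $N$ is generically $r$-transitive on $Y$. By induction, it acts as $\PGL_{r-1}(F)$ on $\PP^{r-2}(F)$, and $\bar y$ is a frame. So $J=N_{\bar y}$ is the kernel of $N$ on $Y$. Setting $B=G_{\bar y}^\circ$, we have $J^\circ\le B$ and
\[\rk J=\rk G-(2r+\epsilon)-r(r-2)=\rk B-\epsilon.\]

First suppose $\epsilon=1$. Let $D$ be the kernel of $B$ on $B/J^\circ$. By Fact~\ref{f.hru}, $\rk D\ge\rk B-3>\rk G-tr$. Since $D\le J$ is normal in $B$, it fixes $BY$ pointwise. By Lemma~\ref{l.nohyper}, $\rk BY=r-2$. So $BY$ carries only finitely many types of rank $r-2$, and the connected group $B$ fixes $q$. But then $B\le J$, a contradiction.

Thus $\epsilon=0$, and $B=J^\circ$ is normal in $N$. Take $x$ in the generic orbit of $B$, and let $H=B_x^\circ$. This is the connected stabilizer of the $t-1$ points $y_1,\dots,y_r,x$, which are in general position. As $N$ preserves $Bx$, we have $N=BN_x^\circ$. So $N_x^\circ$ is transitive on $Y$, and it normalizes $H$. Therefore the orbit $Z=N_G^\circ(H)y_1$ contains $Y$.

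Since $H$ fixes $Z$ pointwise, Lemma~\ref{l.nohyper} gives $\rk Z=r-2$. So $q$ is the generic type of $Z$, which implies $N_G^\circ(H)\le N$ and $Z=Y$. Now choose $g\in G$ that exchanges $y_2$ and $x$ and fixes the other $y_i$. It normalizes $H$ and fixes $y_1$, so it preserves $Z$. Hence $x\in Y$. But $B$ fixes $Y$ pointwise, while $Bx$ is generic in $X$. This is the final contradiction.
\end{proof}

\begin{proof}[Proof of the Corollary]
For the first part, suppose $t\ge r+2$, and apply the Theorem to the group induced on the generic orbit of $G$ on $X$. That group has rank $r(r+2)$, so $t=r+2$.

For the second part, \cite[Proposition~2.3]{BC08} gives $\rk G\le r\cdot\gtd(G,X)+r(r-1)/2$ for primitive $(G,X)$. If $\gtd(G,X)\le r+1$, this is at most $r(3r+1)/2$. Otherwise the Theorem gives $\rk G=r(r+2)$, which satisfies the same bound since $r\ge3$.
\end{proof}

\begin{thebibliography}{ABC08}

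\bibitem[ABC08]{ABC08} T.~Alt\i nel, A.~Borovik, and G.~Cherlin, \emph{Simple groups of finite Morley rank}, Math. Surveys Monogr. 145, Amer. Math. Soc., 2008.

\bibitem[AB08]{AB08} T.~Alt\i nel and J.~Burdges, On analogies between algebraic groups and groups of finite Morley rank, \emph{J. Lond. Math. Soc.} 78 (2008), 213--232.

\bibitem[AW18]{AW18} T.~Alt\i nel and J.~Wiscons, Recognizing $\PGL_3$ via generic $4$-transitivity, \emph{J. Eur. Math. Soc.} 20 (2018), 1525--1559.

\bibitem[AW19]{AW19} T.~Alt\i nel and J.~Wiscons, Towards the recognition of $\PGL_n$ via a high degree of generic transitivity, \emph{Comm. Algebra} 47 (2019), 206--215.

\bibitem[AW25]{AW25} T.~Alt\i nel and J.~Wiscons, Bounding the degree of generic sharp transitivity, \emph{J. Group Theory} (2025), doi:10.1515/jgth-2024-0152.

\bibitem[BB22]{BB22} A.~Berkman and A.~Borovik, Groups of finite Morley rank with a generically multiply transitive action on an abelian group, \emph{Model Theory} 1 (2022).

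\bibitem[BB24]{BB24} A.~Berkman and A.~Borovik, Groups acting generically multiply transitively on solvable groups, arXiv:2402.06987.

\bibitem[BT73]{BT73} A.~Borel and J.~Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, \emph{Ann. of Math.} 97 (1973), 499--571.

\bibitem[BC08]{BC08} A.~Borovik and G.~Cherlin, Permutation groups of finite Morley rank, in \emph{Model theory with applications to algebra and analysis, Vol.~2}, London Math. Soc. Lecture Note Ser. 350, Cambridge Univ. Press, 2008, 59--124.

\bibitem[BN94]{BN94} A.~Borovik and A.~Nesin, \emph{Groups of finite Morley rank}, Oxford Logic Guides 26, Oxford Univ. Press, 1994.

\bibitem[BP90]{BP90} A.~Borovik and B.~Poizat, Tores et $p$-groupes, \emph{J. Symbolic Logic} 55 (1990), 478--491.

\bibitem[BuC09]{BuC09} J.~Burdges and G.~Cherlin, Semisimple torsion in groups of finite Morley rank, \emph{J. Math. Log.} 9 (2009), 183--200.

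\bibitem[Ch05]{Ch05} G.~Cherlin, Good tori in groups of finite Morley rank, \emph{J. Group Theory} 8 (2005), 613--621.

\bibitem[De09]{De09} A.~Deloro, Steinberg's torsion theorem in the context of groups of finite Morley rank, \emph{J. Group Theory} 12 (2009), 709--710.

\bibitem[FT78]{FT78} W.~Feit and J.~Tits, Projective representations of minimum degree of group extensions, \emph{Canad. J. Math.} 30 (1978), 1092--1102.

\bibitem[FJM25]{FJM25} J.~Freitag, L.~Jimenez, and R.~Moosa, Finite-dimensional differential-algebraic permutation groups, \emph{J. Inst. Math. Jussieu} 24 (2025), 603--626.

\bibitem[FM25]{FM25} J.~Freitag and R.~Moosa, Bounding nonminimality and a conjecture of Borovik--Cherlin, \emph{J. Eur. Math. Soc.} 27 (2025), 589--613.

\bibitem[Hu75]{Hu75} J.~E. Humphreys, \emph{Linear algebraic groups}, Grad. Texts in Math. 21, Springer, 1975.

\bibitem[KR26]{KR26} U.~Karhum\"aki and N.~Ramsey, The Borovik--Cherlin conjecture holds in ACF, arXiv:2609.02198.

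\bibitem[Pi96]{Pi96} A.~Pillay, \emph{Geometric stability theory}, Oxford Logic Guides 32, Oxford Univ. Press, 1996.

\bibitem[Poi01]{Poi01} B.~Poizat, Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner, \emph{J. Symbolic Logic} 66 (2001), 1637--1646.

\bibitem[Pop07]{Pop07} V.~L. Popov, Generically multiple transitive algebraic group actions, in \emph{Algebraic groups and homogeneous spaces}, Tata Inst. Fund. Res., 2007, 481--523.

\bibitem[Wa76]{Wa76} A.~Wagner, The faithful linear representation of least degree of $S_n$ and $A_n$ over a field of characteristic $2$, \emph{Math. Z.} 151 (1976), 127--137.

\end{thebibliography}
\end{document}
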